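# The sharp constant in Pleijel's nodal domain theorem is 2/π

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Laplace eigenfunction with eigenvalue $\lambda$ on a compact surface $M$ has at most $\lambda|M|/(2\pi^2)+o(\lambda)$ nodal domains. The boundary may be empty or piecewise smooth, with the Dirichlet or the Neumann condition. Hence the optimal constant in Pleijel's theorem in dimension two is $2/\pi$, as conjectured by I. Polterovich. The proof rests on an explicit divergence identity for solutions of the Helmholtz equation, whose nonnegative remainder vanishes for $\sin x\sin y$.

## 1. Introduction

Throughout, $M$ is a compact connected smooth Riemannian surface of area $|M|$. It is either closed, or the closure of a domain in a larger surface, for instance the plane. In the second case we assume that $\partial M$ is piecewise smooth with corner angles in $(0,2\pi)$, and we impose the Dirichlet or the Neumann condition.

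For a real eigenfunction, $\Delta u+\lambda u=0$, let $N(u)$ be the number of nodal domains, that is, of components of $\{u\ne0\}$. Let $u_n$ be any eigenfunction for the $n$-th eigenvalue $\lambda_n$.

### Previous results

Courant's theorem gives $N(u_n)\le n$. For planar domains with the Dirichlet condition, Pleijel [Pl] proved
$$\limsup_{n\to\infty}\frac{N(u_n)}n\le \frac4{j_{0,1}^2}=0.6916\ldots$$
This was extended to manifolds (see [BM]) and to the Neumann condition [Po, L, DFV]. Bourgain [Bou] lowered the constant by about $3\cdot10^{-9}$. Steinerberger [St] and Donnelly [Do] also obtained small improvements; see [HS] for other boundary conditions. To my knowledge these are the best general bounds.

Motivated by [BGS], Polterovich [Po] conjectured that the optimal constant for regular planar domains, with either boundary condition, is $2/\pi=0.6366\ldots$ This value is attained on rectangles. The conjectured bound was known in special cases: irrational rectangles (see [HH]), the disc [Bob], and eigenfunctions of the square without singular points [J].

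The general bounds above treat the nodal domains as an arbitrary partition into sets with first eigenvalue $\lambda$. Steinerberger [St] observed that, because of the hexagonal tiling, no such argument can go below about $0.676$. Helffer and Hoffmann-Ostenhof [HH] showed that bipartiteness of the partition does not remove this barrier, and stated the hexagonal bound as a separate conjecture.

### New results

**Theorem 1.** *As $\lambda\to\infty$, uniformly over real eigenfunctions $u$ of $M$ with eigenvalue $\lambda$,*
$$N(u)\le \frac{\lambda|M|}{2\pi^2}+o(\lambda).$$
*Consequently*
$$\limsup_{n\to\infty}\frac{N(u_n)}{n}\le\frac2\pi .$$

The second statement follows from the first and Weyl's law $\lambda_n\sim4\pi n/|M|$. The constant is attained on every rectangle $[0,l_1]\times[0,l_2]$, by $\sin(j\pi x/l_1)\sin(k\pi y/l_2)$ with $j/l_1\sim k/l_2$, or by the corresponding cosines.

On flat tori there is an exact inequality with a rigid equality case. Call $u$ a *checkerboard* if, after a rigid motion, it is a multiple of $\sin kx\,\sin ky$.

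**Theorem 2.** *Let $u$ be a real eigenfunction with eigenvalue $\lambda>0$ on a flat torus $\mathbb T$. The number of nodal domains of $u$ that lift to bounded domains in $\mathbb R^2$ is at most $\lambda|\mathbb T|/(2\pi^2)$. Equality holds if and only if $u$ is a checkerboard.*

By odd reflection, $N(u)\le\lambda|M|/(2\pi^2)$ for every Dirichlet eigenfunction of every rectangle.

**Corollary 3.** *If $M$ is closed, then*
$$\sum_{u(x)=0}(\operatorname{ord}_xu-1)\le\frac{\lambda|M|}{2\pi^2}+o(\lambda).$$

This improves Dong's bound $\lambda|M|/(4\pi)+O(1)$ for singular points [Dg]. It is sharp on the square torus.

### Method

We use neither the Faber–Krahn inequality nor packing arguments. Scale so that $\lambda=4$. We construct a density $f\ge0$ whose integral over any bounded nodal domain of a solution in the plane is at least $\pi^2/2$, the area of a checkerboard cell. We then show that $f\le1$ up to a divergence. The flux of this divergence cancels between neighbouring nodal domains, because $u$ solves the equation across the nodal set. A general partition has no such cancellation.

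The density is a weighted Jacobian of $\nabla\log|u|$. This is the Alexandrov–Bakelman–Pucci method, applied to principal eigenvalues in [BNV] (see [Ca]) and to nodal extrema in [PS]. The divergence inequality is in the spirit of Dong's inequality for $\Delta\log(|\nabla u|^2+\lambda u^2/2)$ [Dg], but involves one more derivative. That inequality, Proposition 5, is the main new ingredient.

## 2. An auxiliary function

In this section all $\theta$-integrals are over $[0,\pi/2]$. Put
$$\gamma=\cos\theta,\qquad p=1+\gamma,\qquad m=\gamma(1-\gamma),\qquad \kappa=\int m\,d\theta=1-\frac\pi4 .$$
Note that $mp=\cos\theta\sin^2\theta$, so $\int mp\,d\theta=1/3$. For $t\ge0$ define
$$H(t)=\int\frac{t\,m}{t+p}\,d\theta,\qquad G(t)=\kappa-H(t)=\int\frac{mp}{t+p}\,d\theta,$$
$$\rho(t)=4G+2H'+2t(t+2)H''.$$

**Lemma 4.** *We have $0\le H(t)\le\kappa t/(1+t)$, and*
$$t(1+t)(2+t)H''-(1+t)H'+H/t+2tG=0,\tag{1}$$
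$$t(1+t)(2+t)H''+(1+t)^2H'+4(1+t)G=1.\tag{2}$$
*The function $\omega(\xi)=|\xi|^{-4}\rho(|\xi|^{-2})$ is smooth and positive on $\mathbb C$, is $O((1+|\xi|^2)^{-2})$, and satisfies*
$$\int_{\mathbb C}\omega=\frac{\pi^2}2.\tag{3}$$

*Proof.* The bound on $H$ follows from $p\ge1$. We claim that
$$(1+t)(2+t)H'+2(2+t)G-H/t=1.\tag{4}$$
Since $H'=\int mp\,(t+p)^{-2}d\theta$, partial fractions show that the left side is the integral of
$$3mp+\frac{m(2-\gamma-4\gamma^2)}{t+p}-\frac{m^2p}{(t+p)^2}
=3mp-\frac{d}{d\theta}\,\frac{\gamma m\sin\theta}{t+p}.$$
The boundary terms vanish, which proves (4). Differentiating (4) and multiplying by $t$ gives (1). Adding (1) and (4) gives (2).

Next,
$$\rho(t)=\int mp\,\frac{(8p-6)t+4p^2+2p}{(t+p)^3}\,d\theta,\qquad
\omega(\xi)=\int mp\,\frac{8p-6+(4p^2+2p)|\xi|^2}{(1+p|\xi|^2)^3}\,d\theta .$$
This gives smoothness, positivity and decay. Finally,
$$\int_{\mathbb C}\omega=\pi\int_0^\infty\rho\,dt=\pi\int mp\Big(6-\frac2p\Big)d\theta=\pi(2-2\kappa)=\frac{\pi^2}2.\qquad\square$$

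## 3. The pointwise inequality

Let $u\not\equiv0$ be a real solution of $\Delta u+4u=0$ in a planar domain. Write $\partial=\frac12(\partial_x-i\partial_y)$ and $L=\bar\partial\partial=\Delta/4$. Put $a=\partial u$, $b=\partial^2u$, $c=\partial^3u$. The equation gives
$$\bar\partial a=-u,\qquad\bar\partial b=-a,\qquad\bar\partial c=-b.\tag{5}$$
Define
$$q=u^2+2|a|^2,\qquad R=q+|b|^2,\qquad J=uq+\operatorname{Re}(\bar a^2b),$$
$$w=J/R,\qquad v=u-w,\qquad S=\bar ac+2ub-a^2 .$$
For a checkerboard such as $\cos2x+\cos2y$, the function $R$ is constant and $v=S=0$.

Let $t=u^2/|a|^2$. From now on $H$, $G$, $\rho$ and their derivatives are evaluated at $t$. Set $h=H/u$ and
$$Y=\kappa\,\partial\log R+h\,\partial w-w\,\partial h-\frac{4Gw+uH'}{\bar a}.\tag{6}$$
The functions
$$h=\int\frac{u\,m\,d\theta}{u^2+p|a|^2},\qquad
\frac G{\bar a}=\int\frac{a\,mp\,d\theta}{u^2+p|a|^2},\qquad
\frac{H'}{\bar a}=\int\frac{a|a|^2mp\,d\theta}{(u^2+p|a|^2)^2}\tag{7}$$
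are smooth and homogeneous of degree $-1$ in $(u,a)\ne(0,0)$. So $Y$ is smooth on $\{q>0\}$.

Where $u\neq0$, put $g=a/u=\partial\log|u|$. Then $\bar\partial g=-(1+|g|^2)$ and $\partial g=b/u-g^2$. Define
$$\mathcal J=|\bar\partial g|^2-|\partial g|^2=\tfrac14\det D^2\log|u|,\qquad f=\omega(g)\max(\mathcal J,0),$$
and set $f=0$ where $u=0$. Since $\mathcal J\le(1+|g|^2)^2$, Lemma 4 shows that $f$ is bounded by an absolute constant.

**Proposition 5.** *On $\{q>0\}$,*
$$1+\operatorname{Re}\bar\partial Y\ \ge\ f+\kappa\left(\frac{|S|^2}{R^2}+\frac{4v^2}q\right).\tag{8}$$

*Proof.* By continuity, and since $f\geq0$, it suffices to consider points with $ua\ne0$. Both sides are unchanged if we rotate the coordinates or multiply $u$ by a positive constant. So we may assume $a=1$ at the point considered. We always differentiate first and then put $a=1$. At the point, $t=u^2$ and $q=2+t$. With $\beta=\operatorname{Re}b$, the definitions give
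$$\beta=J-uq,\qquad u|b|^2-\beta=vR,\qquad w|b|^2-\beta=vq.\tag{9}$$

**Step 1: derivatives of $R$ and $w$.** The rules (5) give, at every point,
$$\partial q=2\bar ab,\qquad \partial R=\bar bc+\bar ab,\qquad LR=|c|^2-|a|^2,$$
$$\partial J=aR+\tfrac12\bar aS,\qquad \bar\partial S=\partial R,\qquad
LJ=-uR+a\,\bar\partial R+\tfrac12\bar bS+\tfrac12\bar a\,\partial R .$$
Put
$$\sigma=S/R,\qquad P=\partial\log R,\qquad F=L\log R,\qquad s=\operatorname{Re}\big(\sigma(1-2w\bar b)\big).$$
At our point $c=R\sigma+1-2ub$. Using (9), we find
$$P=\bar b\sigma-2v,\qquad
\frac{LR}R=R|\sigma|^2+2\operatorname{Re}\big(\sigma(1-2u\bar b)\big)+4uv,\qquad
\frac{LJ}R=-w+2\operatorname{Re}P.$$
Since $F=LR/R-|P|^2$ and $\partial w=1+\sigma/2-wP$, it follows that
$$F=q|\sigma|^2+2s+4wv,\qquad \operatorname{Re}\partial w=1+2wv+\frac s2.\tag{10}$$
The product rule for $J=wR$ reads
$$LJ/R=Lw+2\operatorname{Re}(\bar P\,\partial w)+w(F+|P|^2).$$
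Hence $Lw=-w-wF+w|P|^2-\operatorname{Re}(\sigma\bar P)$. By (9) and (10),
$$w|P|^2-\operatorname{Re}(\sigma\bar P)=(w|b|^2-\beta)|\sigma|^2+2vs+4wv^2=vF.$$
Therefore
$$Lw=-w+(v-w)F.\tag{11}$$

**Step 2: the terms containing third derivatives.** From (6),
$$\operatorname{Re}\bar\partial Y=\kappa F+hLw-wLh-4G\operatorname{Re}\partial w-4w\operatorname{Re}\bar\partial(G/\bar a)-\operatorname{Re}\bar\partial(uH'/\bar a).$$
Since $\kappa=G+(v+w)h$, formula (11) gives $\kappa F+hLw=(G+2hv)F-hw$. Define
$$Q=(G+2hv)\,q|\sigma|^2+4hvs+4(G+2hw)v^2 .$$
By (10),
$$(G+2hv)F-4G\operatorname{Re}\partial w=Q-4G(1+uv).$$
As $uv=t-uw$, we obtain
$$\operatorname{Re}\bar\partial Y=Q-4(1+t)G-wT_1-T_2,\tag{12}$$
where
$$T_1=Lh+h+4\operatorname{Re}\bar\partial(G/\bar a)-4uG,\qquad T_2=\operatorname{Re}\bar\partial(uH'/\bar a).$$

**Step 3: the remaining terms.** At our point, (5) gives $L\log u^2=-2-2/t$ and $L\log|a|^2=-2+2u\beta$. We also have
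$$\bar\partial(1/\bar a)=-\bar b,\qquad\partial t=u(q-ub),\qquad Lt=|q-ub|^2-2-2tu\beta.$$
From $H=uh$ we get
$$\partial h=(q-ub)H'-H/t,\qquad uLh=LH+H-2\operatorname{Re}\partial h .$$
Consequently
$$T_2=(1-u\beta)H'+t(q-u\beta)H'',$$
$$uT_1=|q-ub|^2(tH')'-2(1+tu\beta)H'-(2+4t)(q-u\beta)H'+\frac{2(1+t)}tH-4(u\beta+t)G.$$
Now substitute
$$u\beta=uJ-tq,\qquad 1+tq=(1+t)^2,\qquad |q-ub|^2=2q(1+t)^2-2quJ+tR .$$
The result is
$$T_2=t(1+t)qH''+(1+t)^2H'-uJ\,(tH')',$$
$$uT_1=tR\,(tH')'-\rho\,uJ+2(1+t)\Big[t(1+t)qH''-(1+t)H'+H/t+2tG\Big].$$
The bracket vanishes by (1). Using also (2) and $wR=J$, we get
$$wT_1=uJ\,(tH')'-\rho Rw^2,\qquad T_2=1-4(1+t)G-uJ\,(tH')'.$$
So (12) becomes the identity
$$\boxed{\,1+\operatorname{Re}\bar\partial Y=\rho\,Rw^2+Q.\,}\tag{13}$$

**Step 4: the first term is at least $f$.** We have $|g|^2=1/t$, so $\omega(g)=t^2\rho$. Moreover,
$$t^2\mathcal J=(1+t)^2-|ub-1|^2=2uJ-tR=R(w^2-v^2).$$
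Hence $f\le\rho Rw^2$.

**Step 5: positivity of $Q$.** By (9), $|1-2wb|^2=1+4qwv$. Put
$$x_1=\sqrt q\,|\sigma|,\qquad x_2=2|v|,\qquad \alpha_1=h(v-w),\qquad \alpha_2=|h|\sqrt{4wv+1/q}.$$
Then $G+2hv=\kappa+\alpha_1$, $G+2hw=\kappa-\alpha_1$ and $|4hvs|\le2\alpha_2x_1x_2$. Therefore
$$Q\ge(\kappa+\alpha_1)x_1^2-2\alpha_2x_1x_2+(\kappa-\alpha_1)x_2^2\ge\Big(\kappa-\sqrt{\alpha_1^2+\alpha_2^2}\Big)(x_1^2+x_2^2).$$
By the bound on $H$ in Lemma 4,
$$\alpha_1^2+\alpha_2^2=h^2\Big(t+\frac1q\Big)=\frac{(1+t)^2H^2}{tq}\le\kappa^2\frac tq=\kappa^2\Big(1-\frac2q\Big)\le\kappa^2\Big(1-\frac1q\Big)^2.$$
So $Q\ge\kappa(|\sigma|^2+4v^2/q)$. Together with (13) and Step 4, this proves (8). $\square$

After $\bar\partial Y$ is expanded by (5), both sides of (8) are functions of $(u,a,b,c)\in\mathbb R\times\mathbb C^3$. Every such quadruple occurs at the origin for a finite Fourier–Bessel sum. Thus (8) holds for all values of these variables with $q>0$.

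## 4. Singular points and curvature

### Size of the terms

Write
$$Y=\partial\Phi+Z,\qquad\Phi=\kappa\log R+hw,\qquad Z=-2w\,\partial h-\frac{4Gw+uH'}{\bar a}.$$
Both $\Phi$ and $Z$ are functions of $(u,a,b)$. Say that such a function has *size* $\mu$ if it is $O(\mu)$, each derivative in $u,a,\bar a$ multiplies this bound by $q^{-1/2}$, and each derivative in $b,\bar b$ multiplies it by $R^{-1/2}$.

The functions in (7) have size $q^{-1/2}$. The function $w$ has size $qR^{-1/2}$, and $\partial h=ah_u+bh_a-uh_{\bar a}$ has size $R^{1/2}/q$. Hence $hw$ and $Z$ have size $1$. In particular, with absolute constants,
$$\Phi=\kappa\log R+O(1),\qquad Z=O(1).\tag{14}$$
The derivatives of $\log R$ obey the same bounds as those of a function of size $1$. As a function of $(u,a,b,c)$,
$$Y=a\Phi_u+b\Phi_a-u\Phi_{\bar a}+c\,\Phi_b-\bar a\,\Phi_{\bar b}+Z.\tag{15}$$
Since $|ac|\le|S|+2R$, we conclude that
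$$|\Phi_b|=|Y_c|\le CR^{-1/2},\qquad |aY_b|\le C\big(1+|S|/R\big).\tag{16}$$

### Removing singular points

The singular set $\{q=0\}$ of a nonzero solution on a surface is discrete in the interior [Ch]. We use the following standard fact.

**(R)** *Suppose $\Psi$ is continuous off a discrete set and bounded above near each point of that set. If $\Delta\Psi\ge f_0+\operatorname{div}W$ off the set, with $f_0$ and $W$ bounded, then $\Psi\in L^1_{\rm loc}$ and the inequality holds everywhere in the sense of distributions.*

To see this, work in an isothermal chart and subtract the Newtonian potential of the localized right side, which is continuous. The difference is subharmonic on a punctured disc and bounded above, so it extends subharmonically across the puncture.

### Curved metrics

Consider a metric $e^{2\varphi}|dz|^2$ with Gauss curvature $K$. On a quantity $\psi$ of weight $j\in\mathbb Z$, use the covariant derivatives
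$$\partial\psi=e^{-\varphi}(\psi_z-j\varphi_z\psi),\qquad\bar\partial\psi=e^{-\varphi}(\psi_{\bar z}+j\varphi_{\bar z}\psi).$$
Functions have weight $0$. The operator $\partial$ raises the weight by one, $\bar\partial$ lowers it by one, and conjugation changes its sign. We have
$$(\bar\partial\partial-\partial\bar\partial)\psi=\tfrac12jK\psi,$$
and $\bar\partial\partial=\Delta/4$ on functions. If $\psi$ has weight one, then $\operatorname{Re}\bar\partial\psi$ is the divergence of a vector field of length $|\psi|/2$.

For a solution of $\Delta u+4u=0$, define $a,b,c$ with these derivatives. Define $q,R,S,g,\mathcal J,f,\Phi,Z$ and $Y$ as the same functions of $(u,a,b,c)$ as before, with $Y$ given by (15). The rules (5) become
$$\bar\partial a=-u,\qquad\bar\partial b=-a+\tfrac12Ka,\qquad\bar\partial c=-b+\tfrac32Kb+\tfrac12a\,\partial K.\tag{17}$$

**Proposition 6.** *Let $u\not\equiv0$ solve $\Delta u+4u=0$ on a coordinate disc $U$ on which $|K|+|\nabla K|\le\varepsilon\le1$. For every $0\le\chi\in C_c^\infty(U)$,*
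$$\int\chi f\le(1+C\varepsilon)\int\chi+C\int\Big(|\nabla\chi|+(1+|\log R|)\,|\Delta\chi|\Big),$$
*where $C$ is absolute.*

*Proof.* Replacing $(a,b,c)$ by $(e^{i\alpha}a,e^{2i\alpha}b,e^{3i\alpha}c)$ fixes $\Phi$ and multiplies $Y$ and $Z$ by $e^{i\alpha}$. So the chain rule applies to their covariant derivatives. By (17), $\bar\partial Y$ differs from its flat expression by
$$\tfrac12KaY_b+\big(\tfrac32Kb+\tfrac12a\,\partial K\big)Y_c .$$
By (16), this has modulus at most
$$C\varepsilon(1+|S|/R)\le\kappa|S|^2/R^2+C'\varepsilon.$$
Thus (8) gives $f\le1+C'\varepsilon+\operatorname{Re}\bar\partial Y$.

By (15) and (17), $Y=\partial\Phi+Z-\frac12K\bar a\,\Phi_{\bar b}$, and the last two terms are bounded. Hence, on $\{q>0\}$,
$$f\le1+C'\varepsilon+\tfrac14\Delta\Phi+\operatorname{div}W,\qquad|W|\le C.$$
By (14) and (R), this holds on all of $U$. Test it against $\chi$ and use (14). $\square$

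## 5. Proof of Theorem 2

Scale so that $\lambda=4$. Let $D$ be a bounded nodal domain of the lift of $u$. No nonzero translation preserves $D$, so $D$ projects injectively to $\mathbb T$.

For each $\xi\in\mathbb C$, the function $\log|u|-2\operatorname{Re}(\xi z)$ attains its maximum over $D$. At a maximum point, $g=\xi$ and $\mathcal J\ge0$. The absolute Jacobian of $g$ is $|\mathcal J|$, so the area formula and (3) give
$$\int_Df\ge\int_{\mathbb C}\omega=\frac{\pi^2}2 .$$

Let $\mathcal D$ be the minimum of $1$ and $\kappa(|S|^2/R^2+4v^2/q)$. By (8), (14) and (R),
$$f+\mathcal D\le1+L\Phi+\operatorname{Re}\bar\partial Z$$
in the sense of distributions on $\mathbb T$. If $N_0$ is the number of nodal domains with bounded lifts, integration gives
$$\frac{\pi^2}2N_0+\int_{\mathbb T}\mathcal D\le|\mathbb T| .$$
This is the stated inequality. Checkerboards give equality, since their cells have area $\pi^2/2$.

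Conversely, equality forces $S=0$ and $v=0$ on $\{q>0\}$. By (5) and analyticity, there is a point where $ab\ne0$. Rotate the coordinates so that $b$ is purely imaginary there. Then at this point
$$u_{xx}=u_{yy}=-2u,\qquad u_{xy}\ne0,\qquad 0=4vR=u_{xy}(uu_{xy}-u_xu_y).$$
So $u$ has the same 2-jet there as some checkerboard $A\sin(\sqrt2x+\theta_1)\sin(\sqrt2y+\theta_2)$. Where $a\ne0$, the equation $S=0$ and (5) express all third derivatives smoothly in terms of the 2-jet. By uniqueness for ordinary differential equations along rays, the two functions agree near the point. By analyticity they agree everywhere. $\square$

## 6. The term log R is negligible

In this section $u$ is an eigenfunction of $M$ with $\|u\|_{L^2(M)}=1$ and $\lambda$ large. Integrals refer to the original metric.

For closed surfaces and smooth boundaries, the next lemma is due to Donnelly and Fefferman [DF]. We include a proof that allows corners.

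**Lemma 7.** *For every nonempty open $V\subset M$ there is $C_V$ such that $\|u\|_{L^2(V)}\ge e^{-C_V\sqrt\lambda}$.*

*Proof.* Let $M'$ be $M$ with its corners removed. We first find a fixed compact set $E\subset M'$ and $c_0>0$ such that $\|u\|_{L^2(E)}\ge c_0$. If there are no corners, take $E=M$.

Otherwise, there is a $C^{1,1}$ vector field $X$, tangent to $\partial M$, with $X=0$ and $\nabla X=\mathrm{Id}$ at each corner. Near a corner with angle different from $\pi$, choose coordinates in which the two arcs lie on the axes, and take $X=x\partial_x+y\partial_y$. If the angle is $\pi$, write the boundary as $y=\eta(x)$ with $\eta(0)=\eta'(0)=0$, and take $X=x\partial_x+(y+x\eta'-\eta)\partial_y$. Cut these fields off and add them.

We use Rellich's identity
$$\operatorname{div}\big(2(Xu)\nabla u-(|\nabla u|^2-\lambda u^2)X\big)=2\nabla X(\nabla u,\nabla u)-(|\nabla u|^2-\lambda u^2)\operatorname{div}X .$$
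The flux through the smooth boundary arcs vanishes under either boundary condition. The flux through circles of radius $r$ about the corners tends to zero along a sequence $r\to0$, because $|X|\le Cr$ there and $u\in H^1$.

Testing the equation against $u\operatorname{div}X$ shows that the last term has integral $O(\sqrt\lambda)$. Thus $\int\nabla X(\nabla u,\nabla u)=O(\sqrt\lambda)$. But $\int|\nabla u|^2=\lambda$, and $\nabla X\ge\frac12\mathrm{Id}$ as a quadratic form near the corners. So a fixed fraction of $\int|\nabla u|^2$ lies in a fixed compact subset of $M'$. Caccioppoli's inequality gives the claim for a slightly larger compact set $E$.

Now double $M'$ along its boundary, if it has one, using Fermi coordinates. This gives a connected surface $\widehat M$ with a locally Lipschitz metric. Extend $u$ oddly or evenly, according to the boundary condition. Then $\tilde u(x,s)=e^{\sqrt\lambda s}u(x)$ is harmonic on $\widehat M\times(-2,2)$.

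Solutions of uniformly elliptic divergence-form equations with Lipschitz coefficients satisfy the three-ball inequality (see [ARRV]): for small concentric balls $B_1\Subset B_2\Subset B_3$,
$$\|\tilde u\|_{L^2(B_2)}\le C\|\tilde u\|_{L^2(B_1)}^\alpha\|\tilde u\|_{L^2(B_3)}^{1-\alpha},$$
with $C$ and $\alpha\in(0,1)$ independent of the solution. Iterating along finitely many chains of balls gives, with new constants,
$$\|\tilde u\|_{L^2(E\times(-1,1))}\le C\|\tilde u\|^\alpha_{L^2(V\times(-1,1))}\|\tilde u\|^{1-\alpha}_{L^2(\widehat M\times(-2,2))}.$$
Hence $c_0\le Ce^{2\sqrt\lambda}\|u\|_{L^2(V)}^\alpha$, which proves the lemma. $\square$

Let $M_\lambda$ denote $M$ with lengths multiplied by $\sqrt\lambda/2$. On $M_\lambda$ we have
$$\Delta u+4u=0,\qquad |M_\lambda|=\lambda|M|/4,\qquad |K|+|\nabla K|=O(1/\lambda).$$
From now on, $q$, $R$ and $f$ are computed on $M_\lambda$.

**Lemma 8.** *Let $E$ be a fixed compact subset of an interior isothermal chart. Then $\int_E|\log R|=o(\lambda)$, with respect to the area of $M$.*

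*Proof.* Interior elliptic estimates on unit balls of $M_\lambda$ give $q\le R\le C_1\lambda$ on a fixed neighbourhood of $E$. So it suffices to show that the nonnegative function $\log(C_1\lambda/q)$ has integral $o(\lambda)$ over $E$.

From $\partial q=2\bar ab$ and (17) we obtain Dong's inequality on $M_\lambda$:
$$L\log q=\frac{2u^2|b|^2}{q^2}-\frac{(2-K)|a|^2}q\ge-2 .$$
By (R), in the original coordinate $z$, the function $\log q+C\lambda|z-z_0|^2$ is subharmonic near $E$ for every $z_0$.

Fix a small $r>0$ and cover $E$ by $O(r^{-2})$ coordinate discs of radius $r$. By Lemma 7, each disc contains a point $z_0$ with $\log q(z_0)\ge-C_r\sqrt\lambda$. The disc is contained in $\{|z-z_0|<2r\}$, and the sub-mean value inequality gives
$$\int_{|z-z_0|<2r}\log(C_1\lambda/q)\le Cr^2\big(C_r\sqrt\lambda+\lambda r^2\big).$$
Summing over the discs,
$$\int_E\log(C_1\lambda/q)\le C_r'\sqrt\lambda+C\lambda r^2,$$
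with $C$ independent of $r$. Divide by $\lambda$, let $\lambda\to\infty$, and then let $r\to0$. $\square$

Let $\chi\ge0$ be a fixed smooth function on $M$ with compact support in an interior coordinate disc. The measure $|\Delta\chi|\,dA$ is invariant under scaling, and $\int_{M_\lambda}|\nabla\chi|=O(\sqrt\lambda)$. So Proposition 6 and Lemma 8 give
$$\int_{M_\lambda}\chi f\le\int_{M_\lambda}\chi+o(\lambda).\tag{18}$$

## 7. Proof of Theorem 1

We localize the argument of Section 5. Distances and areas now refer to $M_\lambda$. The function $u$ is continuous up to the boundary, and we include in the nodal domains the boundary points where $u\ne0$. This does not change their number, because $\partial M$ is Lipschitz.

For a nodal domain $D$, put $u_D=|u|\mathbf 1_D\in H^1\cap C^0$, and choose a point $x_D$ where $u_D$ is maximal. Let $\phi\ge0$ be Lipschitz. Testing the equation against $\phi\min(u_D/\epsilon,1)$ and letting $\epsilon\to0$ gives
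$$\int\nabla u_D\cdot\nabla\phi\le4\int u_D\phi .$$
Moser's estimate for subsolutions, valid up to a Lipschitz boundary, then gives $u_D(x)^2\le C_0\int_{B(x,1)}u_D^2$. Here $C_0$ depends only on $M$, for large $\lambda$. Therefore, for $x\in D$,
$$u_D\le A\,u_D(x)\text{ on }B(x,1)\quad\Longrightarrow\quad|D\cap B(x,1)|\ge\frac1{C_0A^2}.\tag{19}$$

Fix $\tau\ge1$, an integer $\ell\ge1$, and $\delta\in(0,1/2)$. By Vitali's covering theorem, we can choose finitely many disjoint isothermal discs $U_i$ in the interior of $M$, and open sets $V_i\Subset U_i$, such that

- $|\varphi|\le\delta$ on each $U_i$;
- the $V_i$ cover all but a fraction $\delta$ of the area of $M$.

Choose $\chi_i\in C_c^\infty(U_i)$ with $0\le\chi_i\le1$ and $\chi_i=1$ near $\overline{V_i}$. These choices do not depend on $\lambda$. We rescale the coordinates along with the metric, so that $|\varphi|\le\delta$ and $\varphi_z=O(\lambda^{-1/2})$ on $\operatorname{supp}\chi_i$.

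Call $D$ *good* if, for some $r\in\{4,4^2,\dots,4^\ell\}$,
$$u_D(y)<e^{-4\tau r}u_D(x_D)\quad\text{whenever }\operatorname{dist}(y,x_D)=r.\tag{20}$$
We count three classes of nodal domains.

**Domains that are not good.** For each $r=4^j$ with $1\le j\le\ell$, choose a point $y_j$ violating (20). Let $x_j$ maximize $u_D(x)e^{-16\tau\operatorname{dist}(x,y_j)}$.

The maximum is at least $e^{-4\tau r}u_D(x_D)$, so $\operatorname{dist}(x_j,y_j)\le r/4$. It follows that the $\ell$ balls $B(x_j,1)$ are disjoint. By maximality, (19) applies at each $x_j$ with $A=e^{16\tau}$. Thus $|D|\ge\ell/C_\tau$, and there are at most $C_\tau|M_\lambda|/\ell$ such domains.

**Domains with $x_D\notin\bigcup V_i$.** Apply (19) at $x_D$ with $A=1$. Each such domain occupies area at least $1/C_0$ in the unit neighbourhood of the compact set $M_\lambda\setminus\bigcup V_i$. So their number is at most $C_0(\delta+o(1))|M_\lambda|$.

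**Good domains with $x_D\in V_i$.** Let $N_i$ be their number. For large $\lambda$, the closed ball of radius $4^\ell$ about $x_D$ lies in $\{\chi_i=1\}$. On this ball, $|z-z(x_D)|\le2\operatorname{dist}(\cdot,x_D)$.

Let $|\xi|\le\tau$, and let $r$ be as in (20). The function
$$u_D\exp\big(-2\operatorname{Re}(\xi(z-z(x_D)))\big)$$
is strictly larger at $x_D$ than at any point at distance $r$ from $x_D$. So it has a local maximum in $D\cap B(x_D,r)$.

Put $\Gamma=(\log|u|)_z=e^\varphi g$. At the local maximum, $\Gamma=\xi$. Also $|\Gamma_z|\le|\Gamma_{\bar z}|$ there, because the coordinate Hessian of $\log|u|$ is semidefinite. Hence every $\xi$ with $|\xi|\le\tau$ has at least $N_i$ preimages under $\Gamma$ in
$$\Sigma_i=\{\chi_i=1,\ u\ne0,\ |\Gamma|\le\tau,\ |\Gamma_z|\le|\Gamma_{\bar z}|\}.$$

We have
$$\Gamma_{\bar z}=-e^{2\varphi}(1+|g|^2),\qquad\Gamma_z=e^{2\varphi}\partial g+2\varphi_z\Gamma .$$
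So, for large $\lambda$, the quantities $g$, $\partial g$, $\Gamma_z$ and $\Gamma_{\bar z}$ are bounded on $\Sigma_i$ in terms of $\tau$ alone. Since $\omega$ is smooth, on $\Sigma_i$ we get
$$\omega(\Gamma)\big(|\Gamma_{\bar z}|^2-|\Gamma_z|^2\big)\,dx\,dy\le\big(f+C_\tau\delta+o(1)\big)\,dA .$$
The area formula and (18) now give
$$N_i\int_{|\xi|\le\tau}\omega\ \le\ \int\chi_if+(C_\tau\delta+o(1))|U_i|\ \le\ (1+C_\tau\delta+o(1))\,|U_i| .$$

**Conclusion.** All estimates are uniform in $u$. Adding the three counts, we obtain
$$\limsup_{\lambda\to\infty}\ \sup_u\frac{N(u)}{|M_\lambda|}\le\frac{1+C_\tau\delta}{\int_{|\xi|\le\tau}\omega}+C_0\delta+\frac{C_\tau}\ell .$$
Let $\delta\to0$ and $\ell\to\infty$, and then let $\tau\to\infty$. By (3), the right side tends to $2/\pi^2$. Since $|M_\lambda|=\lambda|M|/4$, Theorem 1 follows. $\square$

*Proof of Corollary 3.* The nodal set consists of finitely many circles and a finite graph, in which a singular point $x$ has degree $2\operatorname{ord}_xu$ [Ch]. Writing $\chi$ here for the Euler characteristic, we have
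$$\chi(M)=\sum_D\chi(D)-\sum_x(\operatorname{ord}_xu-1).$$
Each nodal domain is a connected noncompact surface, so $\chi(D)\le1$. Hence the last sum is at most $N(u)-\chi(M)$, and Theorem 1 applies. $\square$

**Remark.** Boundary regularity beyond Lipschitz was used only in Lemma 7, and the weaker bound $\|u\|_{L^2(V)}\ge e^{-o(\lambda)}$ would suffice. Theorem 1 therefore holds on every Lipschitz domain whose eigenfunctions satisfy this bound for each nonempty open $V$. Domains with cusps and higher dimensions are not treated here.
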